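# A Plancherel theorem for virtual permutations and the spectrum of the Ewens–Pitman representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The generalized regular representations of the infinite symmetric group, introduced by Kerov, Olshanski and Vershik, depend on a complex number. We replace that number by an arbitrary function and decompose the resulting representations. Only spherical representations occur, the spectral type is given by an explicit determinantal process, and number rigidity of that process implies multiplicity one. We then solve the problem of harmonic analysis for the Ewens–Pitman measures. The natural representation is multiplicity free and is governed by the singular values of an infinite Gaussian matrix. Its twists undergo two phase transitions and, up to complex conjugation, are pairwise disjoint.

## 1. Introduction

### 1.1. Previous results

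Let $G=S(\infty)\times S(\infty)$ and let $K$ be its diagonal. The group $G$ acts on the space $\mathfrak S=\varprojlim S(n)$ of virtual permutations by $\pi\cdot(g_1,g_2)=g_2^{-1}\pi g_1$. The irreducible representations $T^\omega$ with a $K$-fixed vector are called *spherical*. They are labelled by the points $\omega=(\alpha,\beta)$ of the Thoma simplex $\Omega$. The spherical function of $T^\omega$ is $\chi^\omega(g_1g_2^{-1})$, where each cycle of length $k\ge2$ contributes the factor $\sum\alpha_i^k-\sum(-\beta_j)^k$ to $\chi^\omega$.

Kerov, Olshanski and Vershik [KOV] built representations $T_z$, $z\in\mathbb C$, from the Ewens measures on $\mathfrak S$. They proved multiplicity one and disjointness, and found the spectral type for integer $z$. Borodin and Olshanski [BO1, BO2] described it for the other $z$ by the determinantal process with the Whittaker kernel.

In [KOV, §0.6] the authors ask whether this family and its analytic continuation exhaust the reasonable objects of harmonic analysis on $S(\infty)$. They single out the Ewens–Pitman measures as candidates for an extension. Kerov [Ke] had proved that measures on $\mathfrak S$ built from subordinators are quasi-invariant. In the stable (Ewens–Pitman) case he computed the spherical function of the constant vector at a transposition. To my knowledge, no spectral decomposition on $\mathfrak S$ has been obtained beyond the Ewens case, which is also the setting of the more recent paper [Ne].

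### 1.2. The representations

A *weight* is a Borel function $a:(0,\infty)\to\mathbb C\setminus\{0\}$ with
$$\int_0^\infty|a(x)|^2\min(1,x^{-1})\,dx<\infty \tag{1}$$
and $\int_0^1|a|^2dx/x=\infty$. Let $\Pi_a$ be the Poisson process of intensity $|a(x)|^2dx/x$. Its points have a finite sum $m$.

Take oriented circles whose lengths are these points, and choose independent uniform points $y_1,y_2,\dots$ on their union. The cyclic orders of the $y_i$ define $\pi\in\mathfrak S$. Let $\mu_a$ be the law of $(\pi,m)$; this pair determines the lengths almost surely.

An element of $G$ cuts and reglues finitely many circles and preserves $m$. On $H=L^2(\mu_a)$ define
$$T_a(g)f(\pi,m)=\frac{\prod a(\text{new lengths})}{\prod a(\text{old lengths})}\;f(\pi\cdot g,m).$$
This is a unitary representation (§2.1). There are two main examples.

* If $a=ze^{-x/2}$, then $\pi$ has the Ewens law and is independent of $m$. So $T_a$ is a multiple of $T_z$.
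* If $a=e^{i\tau}x^{-s}$ with $0<s<\frac12$, then $\pi$ has the Ewens–Pitman law $\mu$ with parameters $(2s,0)$. Here $m$ is a function of $\pi$, because the number of lengths exceeding $m\varepsilon$ is asymptotic to $(m\varepsilon)^{-2s}/2s$.

In the second example $T_a$ is therefore the representation on $L^2(\mathfrak S,\mu)$ given by
$$T_{s,\tau}(g)f(\pi)=e^{i\tau c(\pi,g)}\Big(\frac{d\mu(\pi\cdot g)}{d\mu(\pi)}\Big)^{1/2}f(\pi\cdot g),$$
where $c(\pi,g)$, the change in the number of cycles, is the fundamental cocycle of [KOV]. The Ewens–Pitman measure with parameters $(2s,\theta)$ has the $G$-invariant density $\mathrm{const}\cdot m^{-\theta}$ with respect to $\mu$ [PY]. It gives an equivalent representation.

### 1.3. The general theorem

The *Thoma cone* consists of the triples $\omega=(\alpha,\beta,m)$ with $\sum\alpha_i+\sum\beta_j\le m$, so that $\omega/m\in\Omega$ for $m>0$. We also write $\omega$ for the configuration $\{\alpha_i\}\cup\{-\beta_j\}$ in $\mathbb R\setminus\{0\}$. Conversely, a summable configuration is regarded as a point of the cone with $m=\sum_{x\in\omega}|x|$.

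Let $P_\pm$ be the projections of $L^2(\mathbb R)$ onto $L^2(\mathbb R_\pm)$, and put $\hat f(u)=\int f(x)e^{iux}dx$. For a function $b$ satisfying (1), set
$$\varphi_b(u)=2\,\mathrm{Im}\int_0^\infty b(x)\,(e^{iux}-1_{x<1})\,\frac{dx}x .$$
The part $x>1$ is an $L^2$ Fourier transform, and additive constants in $\varphi_b$ will not matter. Let $W_b$ be the Fourier multiplier $e^{i\varphi_b}$, and put
$$P_b=W_bP_-W_b^*,\qquad \mathcal K_b=(P_+-P_-)(P_b-P_-).$$

For $\varepsilon>0$, call $\omega\cap[-\varepsilon,\varepsilon]$ the *inner part* of $\omega$. The remaining *outer part* is finite. Its *charge* $q_\varepsilon$ is the number of its positive points minus the number of its negative points. A law $M$ on configurations is *rigid* if, for every $\varepsilon$, the inner part almost surely determines $q_\varepsilon$. This is a signed version of the number rigidity of Ghosh and Peres [GP].

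Let $M^{(\varepsilon)}$ be obtained from $M$ by keeping the inner part and resampling the outer part. The new outer part is drawn from a fixed law equivalent to Lebesgue measure on all finite outer configurations of the same charge. Put $M^\sharp=\sum_{n\ge1}2^{-n}M^{(1/n)}$.

**Theorem 1.** *Let $a$ be any weight.*

1. *$T_a$ is generated by its $K$-fixed vectors.*
2. *The spectral measure $M_a$ of the constant function is carried by $\{\sum\alpha_i+\sum\beta_j=m\}$. It is the determinantal process with kernel $\mathcal K_a$.*
3. *There are multiplicities $n(\omega)\in\{1,2,\dots,\infty\}$ such that*
$$T_a\cong\int^\oplus n(\omega)\,T^{\omega/m}\,M_a^\sharp(d\omega),$$
*with the total length corresponding to the coordinate $m$ on the cone.*
4. *If $M_a$ is rigid, then $n(\omega)=1$ almost everywhere.*

For $a=ze^{-x/2}$, part 2 gives the determinantal structure found by Borodin and Olshanski. If $z=k$ is a positive integer, $\mathcal K_a$ is a projection of rank $k$ in $L^2(\mathbb R_+)$. Then $M_a^\sharp$ is equivalent to Lebesgue measure on the finite configurations of charge $k$, which is the spectral type found in [KOV, §§6–7].

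### 1.4. The Ewens–Pitman representations

Complex conjugation shows that $T_{s,-\tau}$ has the same spectral data as $T_{s,\tau}$, so we take $0\le\tau\le\pi$. Adding $\pi$ to $\tau$ tensors the representation with $\mathrm{sgn}\times\mathrm{sgn}$. Hence $\tau\mapsto\pi-\tau$ exchanges $\alpha$ and $\beta$. Put
$$p=\frac1{1-s},\qquad v_\pm=2\Gamma(1-s)\sin\Big(\frac{\pi s}2\mp\tau\Big),$$
$$c_\alpha=\frac{1-s}{2\pi s}\sum_\pm\max(v_\pm,0)^p,\qquad c_\beta=\frac{1-s}{2\pi s}\sum_\pm\max(-v_\pm,0)^p .$$

**Theorem 2.** *Let $a=e^{i\tau}x^{-s}$. "Almost surely" refers to $M_a^\sharp$.*

**(a)** *Almost surely $k\,\alpha_k^{s/(1-s)}\to c_\alpha$ and $k\,\beta_k^{s/(1-s)}\to c_\beta$.*

**(b)** *If $\tau<\pi s/2$, the number of nonzero $\beta_j$ is almost surely finite, and each value $0,1,2,\dots$ has positive probability. If $\tau>\pi-\pi s/2$, the same holds for the $\alpha_i$. For all other $\tau$, both numbers are almost surely infinite.*

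**(c)** *Let $Y$ be the infinite matrix of independent centred complex Gaussians with*
$$\mathbb E|Y_{ij}|^2=\frac1{(i-\frac12)^{1/s}+(j-\frac12)^{1/s}},$$
*and let $M$ be the law of the eigenvalues of $YY^*$. The spectral type of $T_{s,0}$ on $\Omega$ is the image of $M^\sharp$ under $\omega\mapsto\omega/m$.*

**(d)** *If $\tau\ne\pi s/2,\ \pi-\pi s/2$, then $T_{s,\tau}$ is multiplicity free.*

**(e)** *The representations $T_{s,\tau}$, $0<s<\frac12$, $0\le\tau\le\pi$, are pairwise disjoint.*

For the $T_z$, and for the complementary and degenerate series, the Thoma parameters are finite in number or decay geometrically [KOV], [BO1, Theorem V]. By (a), every $T_{s,\tau}$ is disjoint from all of these. So those series do not exhaust harmonic analysis on $\mathfrak S$.

I do not determine the multiplicity at the two critical angles, and I do not claim the converse of Theorem 1(4).

The proofs use the limit operators of Olshanski and Okounkov [Ol1, Ok1], Okounkov's Schur measures [Ok2], and the link between quasi-free states and determinantal processes [AL, Ol2]. The martingale step in §4.4 follows the idea of [BQS]. The main new steps are a virial argument that excludes non-spherical components (§2), the passage from rigidity to multiplicity one (§4), and the commutator estimate of §6.

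## 2. Only spherical representations occur

### 2.1. Coordinates

A *$d$-state* $Z$ is a union of oriented circles of finite total length $m$, with distinct marked points $1,\dots,d$. It is described by a triple $(\sigma,t,\eta)$. Here $\sigma(i)$ is the mark following $i$, the number $t_i$ is the length of the arc from $i$ to $\sigma(i)$, and $\eta$ lists the lengths of the unmarked circles. Put
$$a_\sigma(t)=\prod_{\text{cycles }c\text{ of }\sigma}a\Big(\sum_{i\in c}t_i\Big).$$
By the Mecke formula, the state marked by $y_1,\dots,y_d$ has law $m^{-d}\nu_d$, where
$$\nu_d=|a_\sigma(t)|^2\,dt\,\Pi_a(d\eta). \tag{2}$$
Indeed, a circle of length $x$ has intensity $|a(x)|^2dx/x$, and the position of its first mark contributes a factor $x$.

An element $(g_1,g_2)\in S(d)\times S(d)$ replaces $\sigma$ by $g_2^{-1}\sigma g_1$, permutes the $t_i$ by $g_1$, and fixes $\eta$. So (2) shows that $T_a$ is unitary.

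Let $H_d\subset H$ consist of the functions of the $d$-state. The union of the $H_d$ is dense. By the Hewitt–Savage law, $H_d$ is the space of vectors fixed by the subgroup $K_d\subset K$ that fixes $1,\dots,d$. In particular, $H_0=L^2(\Pi_a)$ is the space of $K$-fixed vectors. Multiplication by $m^{-d/2}$ identifies $H_d$ with $L^2(\nu_d)$.

In a formula for the value of a function at $Z$, we write $f[Z']$ for $f(Z')\prod_{Z'}a/\prod_Za$. The products run over the lengths of the circles, and all but finitely many factors cancel. This multiplier is a cocycle. Hence identities between operations on states give identities between operators.

### 2.2. Limit operators

Write $T^\ell(g)=T_a(e,g)$ and $T^r(g)=T_a(g,e)$. Define
$$A_i=m\lim_N\frac1N\sum_{j\le N,\,j\ne i}T^\ell((i\,j)),\qquad B_i=m\lim_N\frac1N\sum_{j\le N,\,j\ne i}T^r((i\,j)).$$
Let $I_k$ be $m^k$ times the limit of the average of $T^\ell$ over the $k$-cycles of $S(N)$, with $I_1=m$.

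These limits exist strongly, by the law of large numbers applied on each $H_d$. For $i\le d$ they act on $H_d$ as follows.

* $A_if(Z)=\int_Zf[Z^y]\,dy$. To form $Z^y$, cut $Z$ at mark $i$ and at $y$, and reconnect the strands crosswise. The mark stays on its *outgoing* strand.
* $B_i$ is given by the same formula, but the mark stays on its *incoming* strand.
* $I_kf(Z)=\int_{Z^k}f[Z^{y_1,\dots,y_k}]\,dy$. Here we cut at $y_1,\dots,y_k$ and join the incoming strand at $y_j$ to the outgoing strand at $y_{j+1}$, cyclically.

These operators are bounded and self-adjoint wherever $m$ is bounded, and they commute. For $A_i$ and $A_j$, or $B_i$ and $B_j$, this holds because the approximants have commutator $O(1/N)$. For the other pairs the approximants commute.

For $\lambda\vdash n$, let $\omega_\lambda$ be the point of the cone with $m=n$ whose coordinates are the positive numbers among $\lambda_i-i+\frac12$ and $\lambda'_j-j+\frac12$. We use the Vershik–Kerov estimate [VK, BO3]: for fixed $g$, uniformly in $\lambda$,
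$$\chi^\lambda(g)/\dim\lambda=\chi^{\omega_\lambda/n}(g)+O(1/n). \tag{3}$$

**Lemma 3.** *There is a projection-valued measure $E$ on the cone, commuting with $T_a$, whose coordinate $m$ is the total length, and such that:*

1. *$I_k=\sum\alpha_i^k-\sum(-\beta_j)^k$ for $k\ge2$;*
2. *$\langle T_a(g_1,g_2)u,v\rangle=\int\chi^{\omega/m}(g_1g_2^{-1})\,d\langle Eu,v\rangle$ for $u,v\in H_0$;*
3. *on the joint spectrum of $E$ and $A_i$, we have $A_i\in\omega\cup\{0\}$.*

*Proof.* For $F\in C(\Omega)$, let $F_N$ act as $F(\omega_\lambda/N)$ on the $\lambda$-isotypic subspace of $T^\ell|_{S(N)}$. By (3), $F_N$ converges strongly to $I_k/m^k$ when $F=\sum\alpha_i^k-\sum(-\beta_j)^k$. These functions generate a dense subalgebra, so $F\mapsto\lim F_N$ is a representation of $C(\Omega)$. Together with $m$ it defines $E$, and (1) of the lemma holds. Averaging over a conjugacy class of $S(N)$ and applying the estimate gives the second claim.

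The eigenvalues of $\sum_{j\le N,\,j\ne i}(i\,j)$ in the representation $\lambda$ are the contents of its removable boxes. Each is within $\frac12$ of a point of $\omega_\lambda$. The set $\{(\omega,x):x\in\omega\cup\{0\}\}$ is closed in $\Omega\times[-1,1]$, so the third claim follows in the limit. ∎

For $F\in C^1(\mathbb R)$ with $F(0)=0$, define
$$I_F=\sum F(\alpha_i)-\sum F(-\beta_j)+F'(0)\Big(m-\sum\alpha_i-\sum\beta_j\Big).$$
Then $I_{x^k}=I_k$ and $|I_F|\le m\sup_{[-m,m]}|F'|$.

### 2.3. Commutators with a shift

Fix $d\ge1$ and $L<\infty$. Let $\mathcal H\subset L^2(\nu_d)$ consist of the functions vanishing for $m>L$. Write $A=A_d$ and $B=B_d$.

Let $Z+t$ be obtained from $Z$ by inserting a segment of length $t$ just after mark $d$, and put $R_tf(Z)=f[Z+t]$. After multiplication by $a_\sigma$, this is the backward shift in the variable $t_d$. So $R_t$ and $R_t^*$ are strongly continuous contraction semigroups, and $R_t$ preserves $\mathcal H$.

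**Lemma 4.** *On $\mathcal H$ the following hold.*

**(i)** $[R_t,I_F]=\int_0^tR_{t-r}\,F'(B)\,R_r\,dr$.

**(ii)** *On the joint spectrum, the multisets $\{A_1,\dots,A_d\}$ and $\{B_1,\dots,B_d\}$ coincide.*

**(iii)** $\ker B=0$.

**(iv)** *If $v\in A\mathcal H$ is orthogonal to $H_{d-1}$, then $\langle[R_t,A]v,v\rangle=o(t)$ as $t\to0$.*

*Proof.* (i) By approximation in $C^1[-L,L]$, we may take $F=x^k$. The value $R_tI_kf(Z)$ is an integral over $k$ cut points on $Z+t$. The part where no cut point lies in the new segment equals $I_kR_tf(Z)$.

Otherwise, let $r$ be the distance from mark $d$ to the first cut point in the segment. By cyclic symmetry we may assume that this point is $y_1$, at the cost of a factor $k$. The other points then range over a copy of $Z+(t-r)$. The operation reconnects $Z+(t-r)$ cyclically at $(d,y_2,\dots,y_k)$, with the mark on its incoming strand, and then inserts length $r$ after the mark. Integrating over $y_2,\dots,y_k$ gives $R_{t-r}B^{k-1}R_rf(Z)$.

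(ii) Let $\widetilde R_t$ be the product of the analogous shifts for all $d$ marks. By (i), $t^{-1}[\widetilde R_t,I_k]\to k\sum_iB_i^{k-1}$ strongly. Reversing all orientations is a unitary operator that commutes with $\widetilde R_t$ and $I_k$ and exchanges $A_i$ with $B_i$. Hence $\sum A_i^{k-1}=\sum B_i^{k-1}$ for every $k$.

(iii) Let $O_r$ be an unmarked circle of length $r$. For $h\in C_c(0,\infty)$ put
$$D_hf(Z)=\int h(r)\,f[Z\sqcup O_r]\,\frac{dr}r .$$
This operator is bounded on $\mathcal H$, by Cauchy–Schwarz and the Mecke formula, because the number of circles with length in $\operatorname{supp}h$ is bounded. The terms of $D_hB$ that do not occur in $BD_h$ are those with the cut point on $O_r$, and they produce the state $Z+r$. Thus
$$[D_h,B]=\int h(r)R_r\,dr.$$
If $Bv=0$, it follows that $\int h(r)\langle R_rv,v\rangle\,dr=0$ for all $h$. So $\langle R_rv,v\rangle=0$ for all $r>0$, and $v=0$.

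(iv) Let $1_t$ be the indicator of the event that $d$ is the only mark on a circle of length less than $t$. We first show that
$$\|1_tA\|\le2\sqrt{Lt}. \tag{4}$$
Split the integral defining $1_tAw(Z)$ according to whether $y$ lies on that circle. In each part, apply Cauchy–Schwarz and then the unitarity of $T^\ell((d,d+1))$ on $L^2(\nu_{d+1})$, where $\nu_{d+1}=\nu_d(dZ)\,dy$.

If $y$ is on the circle, the first step gives a factor $t$ and the second gives at most $L\|w\|^2$. If it is not, the first step gives a factor $L$. After the transposition, mark $d+1$ lies within distance $t$ after mark $d$, so the second step gives at most $t\|w\|^2$. This proves (4).

Let $\iota$ be the pullback from $(d-1)$-states to $d$-states under erasing mark $d$. It is bounded wherever $m$ is bounded, and the hypothesis says that $\iota^*v=0$. For a $(d-1)$-state $Z'$, let $v_r(Z')=a(r)\,v(Z'\sqcup O_r^d)$, where the circle $O_r^d$ has length $r$ and carries mark $d$. By (2) and (4),
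$$\int_0^t\|v_r\|^2dr=\|1_tv\|^2=O(t).$$

Cut points outside the new segment contribute equally to $R_tA$ and $AR_t$. A cut point in the segment, at distance $r$ from the mark, splits off $O_r^d$ and leaves $Z+(t-r)$ with mark $d$ erased. Hence $[R_t,A]v=\int_0^tR_{t-r}\,\iota v_r\,dr$. Therefore
$$|\langle[R_t,A]v,v\rangle|\le\sqrt t\;\|1_tv\|\;\sup_{r\le t}\|\iota^*R_r^*v\|=o(t).\qquad∎$$

### 2.4. Proof of Theorem 1(1)

Let $H'$ be the orthogonal complement of $T_a(G)H_0$, and suppose that $H'\ne0$. The projection onto $H_d$ is a strong limit of averages over finite subgroups of $K_d$, so it preserves $H'$. Hence there is a least $d\ge1$ with $\mathcal N=H'\cap H_d\ne0$, and $\mathcal N\perp H_{d-1}$. The space $\mathcal N$ is invariant under $S(d)\times S(d)$, under $E$, and under the spectral projections of $A_i$ and $B_i$ for $i\le d$. Choose $L$ so that $\mathcal N\cap\mathcal H\ne0$.

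By Lemma 4(ii), for some $j$ we have $A_d=B_j$ on a nonzero spectral subspace of $\mathcal N\cap\mathcal H$. The operator $T^r((j\,d))$ commutes with $A_d$ and conjugates $B_j$ to $B_d$. So we may assume that $A=B$ on this subspace. By Lemma 4(iii) and Lemma 3, their common value is a nonzero point of $\omega$.

Nonzero points of $\omega$ are isolated. By countability we can therefore find rational open intervals $U\Subset U'\Subset\mathbb R\setminus\{0\}$, an integer $n\ge1$, and a smaller nonzero spectral subspace with the following property: $A=B\in U$, and this value is the only point of $\omega$ in $U'$, with multiplicity $n$.

Take a unit vector $v$ in that subspace and a real $F\in C_c^1(U')$ with $F(x)=x$ on $U$. Then
$$(I_F\mp nA)v=0,\qquad F'(B)v=v,\qquad v\in A\mathcal H,$$
where the sign depends on the half-line containing $U$. The operator $I_F\mp nA$ is self-adjoint. So Lemma 4(i) and (iv) give
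$$0=\langle[R_t,I_F\mp nA]v,v\rangle=t+o(t),$$
a contradiction. ∎

Now write $H_0=\int^\oplus\mathcal V_\omega$ according to $E$. By Lemma 3, the map $T_a(g)u\mapsto\big(T^{\omega/m}(g)\xi_\omega\otimes u(\omega)\big)_\omega$ is isometric, where $\xi_\omega$ is the spherical vector. Its range is stable under multiplication by functions of $\omega$ and is total in almost every fibre. So it extends to a unitary equivalence.

It remains to find the spectral type and multiplicity of $E$ on $H_0$.

## 3. Spectral measures of coherent vectors

Let $\mathfrak h=L^2((0,\infty),dx/x)$. For $h\in\mathfrak h$ vanishing near $0$, put
$$e_h(\eta)=\exp\Big(-\int h\bar a\,\frac{dx}x\Big)\prod_{x\in\eta}\Big(1+\frac{h(x)}{a(x)}\Big).$$
These are the standard exponential vectors of $L^2(\Pi_a)$. They satisfy $\langle e_h,e_{h'}\rangle=e^{\langle h,h'\rangle}$, extend continuously to all $h\in\mathfrak h$, and are total.

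For $b=a+h$ let $\Phi_b=e_h/\|e_h\|$; the function $b$ is allowed to vanish. Adding a circle of length $x$ multiplies $\Phi_b$ by $b(x)/a(x)$. Let $M_b=\langle E(\cdot)\Phi_b,\Phi_b\rangle$. Note that $\Phi_a=1$.

We use the following convention. Let $P$ be a projection and $\mathcal K=(P_+-P_-)(P-P_-)$. Suppose that $1_{|x|>\varepsilon}\mathcal K$ is Hilbert–Schmidt for all $\varepsilon>0$. The block-diagonal part of $\mathcal K$ equals $\mathcal K\mathcal K^*$, so it is locally trace class. Integrals of $\det[\mathcal K(x_i,x_j)]$ against $f_1\otimes\dots\otimes f_n$ mean the usual polynomials in the traces $\mathrm{tr}(f_{i_1}\mathcal K\cdots f_{i_r}\mathcal K)$, with the block-diagonal part used when $r=1$.

**Proposition 5.** *Let $b\in a+\mathfrak h$ vanish for large $x$. Then $M_b$ is determinantal with kernel $\mathcal K_b$, and $\sum\alpha_i+\sum\beta_j=m$ almost surely.*

*Proof.* **Step 1: approximation by Schur measures.** By (2) and Lemma 3, for $g\in S(d)$,
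$$\int m^d\chi^{\omega/m}(g)\,dM_b=\sum_{\sigma\in S(d)}\int_{\mathbb R_+^d}b_{g^{-1}\sigma}(t)\,\overline{b_\sigma(t)}\,dt. \tag{5}$$
For $g=e$ this is at most $C^dd!$. So $m$ has an exponential moment, and the numbers (5) determine $M_b$.

Put $p_k=N\int_{(k-1)/N}^{k/N}b$. Let $\lambda$ be random with probability proportional to $|s_\lambda(p)|^2$, where the $p_k$ are the values of the power sums. Write $n=|\lambda|$. Then
$$\mathbb E\Big[n(n-1)\cdots(n-d+1)\frac{\chi^\lambda(g)}{\dim\lambda}\Big]=\sum_{\sigma\in S(d)}\sum_{t\in\mathbb N^d}p_{g^{-1}\sigma}(t)\,\overline{p_\sigma(t)}. \tag{6}$$
To see this, let $F(\pi)=\prod_{\text{cycles }c}p_{|c|}=\sum_{\lambda\vdash n}s_\lambda(p)\chi^\lambda(\pi)$ on $S(n)$. Orthogonality of characters gives
$$\frac1{n!}\sum_\pi F(g^{-1}\pi)\overline{F(\pi)}=\sum_{\lambda\vdash n}|s_\lambda(p)|^2\frac{\chi^\lambda(g)}{\dim\lambda}.$$
Sort $\pi$ by its induced permutation $\sigma$ of $1,\dots,d$ and by the numbers of steps $t_i$ from $i$ to $\sigma(i)$. These arcs can be filled in $(n-d)!/(n-\sum t_i)!$ ways. After summation over $n$, the remaining cycles cancel the normalizing constant. This proves (6).

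The step function $p_\sigma(\lceil Nt\rceil)$ tends to $b_\sigma(t)$ in $L^2$. It suffices to check this for one cycle. There it is clear for continuous $b$, and the linear maps $b\mapsto p_\sigma(\lceil Nt\rceil)$ are uniformly bounded on each $L^2(0,R)$.

So $N^{-d}$ times (6) tends to (5). By (3) and the method of moments, $\omega_\lambda/N$ converges in law to $M_b$. The correlation measures converge too, because there are at most $m/\varepsilon$ points outside $[-\varepsilon,\varepsilon]$.

**Step 2: convergence of kernels.** Okounkov's theorem [Ok2] states that $\{\lambda_i-i+\frac12\}$ is determinantal on $\mathbb Z+\frac12$ with kernel $W_NP_-W_N^*$. Here $W_N$ is the convolution operator with symbol $\exp(2i\,\mathrm{Im}\sum p_k\zeta^k/k)$, $|\zeta|=1$. Passing to holes on the negative axis [BOO, Appendix A.3] shows that $\omega_\lambda$ has kernel
$$\mathsf H_NW_N^*,\qquad\mathsf H_N=P_+W_NP_-+P_-W_NP_+ .$$
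In the same way $\mathcal K_b=\mathsf HW_b^*$, where $\mathsf H$ is the off-diagonal part of $W_b$.

Identify $\ell^2(\mathbb Z+\frac12)$ with the step functions of mesh $1/N$, so that $\zeta=e^{iu/N}$. Normalize all symbols to equal $1$ at $u=0$. They then converge pointwise to $w=e^{i\varphi_b}$. Hence $W_N$, $W_N^*$ and $\mathsf H_N$ converge strongly to $W_b$, $W_b^*$ and $\mathsf H$.

Let $X$ be multiplication by $x$, and let $X_N$ be its midpoint discretization. Then
$$\big\||X_N|^{1/2}\mathsf H_N\big\|_{HS}^2=\frac{\mathbb E|\lambda|}N=\frac1N\sum|p_k|^2\longrightarrow\int|b|^2dx .$$
Let $j$ be the inverse Fourier transform of $w$. The kernel of $\mathsf H$ is $j(x-y)1_{xy<0}$. Since $\varphi_b'=2\,\mathrm{Re}\,\hat b$, Plancherel's theorem gives
$$\big\||X|^{1/2}\mathsf H\big\|_{HS}^2=\frac12\int y^2|j(y)|^2dy=\frac1{4\pi}\int|\varphi_b'|^2du=\int|b|^2dx. \tag{7}$$
Weak convergence together with convergence of norms gives $|X_N|^{1/2}\mathsf H_N\to|X|^{1/2}\mathsf H$ in Hilbert–Schmidt norm. So all the traces defining the correlation measures converge, and $M_b$ has kernel $\mathcal K_b$.

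Finally, (7) equals $\mathbb E\sum_{x\in\omega}|x|$. By (5) with $d=1$, it also equals $\mathbb E\,m$. Hence $\sum_{x\in\omega}|x|=m$ almost surely. ∎

These vectors $\Phi_b$ are total in $H_0$. So $E$ is carried by $\{\sum\alpha_i+\sum\beta_j=m\}$, and we regard it as a measure on configurations.

## 4. Spectral type and multiplicity

### 4.1. Fermions

Let $\psi^*(f)$ and $\psi(f)$, $f\in L^2(\mathbb R)$, satisfy the canonical anticommutation relations (CAR). A unit vector is a *Slater vector* for a projection $P$ if it is killed by $\psi^*(\operatorname{ran}P)$ and by $\psi(\ker P)$.

A state is *quasi-free* with covariance $S$ if it vanishes on monomials with unequal numbers of $\psi$ and $\psi^*$, and satisfies Wick's formula
$$\langle\psi^*(f_n)\cdots\psi^*(f_1)\psi(g_1)\cdots\psi(g_n)\rangle=\det[\langle Sf_i,g_j\rangle].$$
A Slater vector defines a quasi-free state with $S=P$, and such a state is pure. Applying one $\psi(f)$ or $\psi^*(f)$ to a Slater vector gives zero or a multiple of a Slater vector.

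Put $\zeta=(\frac12+iu)/(\frac12-iu)$. The functions with Fourier transforms $\zeta^k/(\frac12-iu)$, $k\in\mathbb Z$, form an orthonormal basis of $L^2(\mathbb R)$. Those with $k<0$ span $L^2(\mathbb R_-)$. Let $\mathcal F=\bigoplus_{q\in\mathbb Z}\mathcal F_q$ be the infinite wedge space on this basis, graded by charge. It is an irreducible CAR module.

We use the classical boson–fermion correspondence [Ok2]. The space $\mathcal F_0$ has an orthonormal basis $|\lambda\rangle$ indexed by partitions. For a finitely supported sequence $(p_k)$, the vector $\sum s_\lambda(p)|\lambda\rangle$ is a multiple of a Slater vector. Its projection is the conjugate of $P_-$ by the multiplier $\exp(2i\,\mathrm{Im}\sum p_k\zeta^k/k)$.

Define $h_k$ by $\int h_k(x)e^{iux}dx/x=(\zeta^k-(-1)^k)/k$. Up to sign, $h_k=k^{-1}xe^{-x/2}L^{(1)}_{k-1}(x)$. These Laguerre functions form an orthogonal basis of $\mathfrak h$, with $\|h_k\|^2=1/k$. By the Cauchy identity, the map
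$$e_{\sum p_kh_k}\longmapsto\sum_\lambda s_\lambda(p)|\lambda\rangle$$
extends to a unitary identification $H_0=\mathcal F_0$.

Under this identification, $\Phi_{a+h}$ is a Slater vector for $P_h$ whenever $h$ is a finite combination of the $h_k$. The same then holds for every $h\in\mathfrak h$, since $h\mapsto P_h$ is strongly continuous.

Now replace $\psi^*(f)$ by $\psi^*(W_a^*f)$ and keep the old notation. The module remains irreducible, and

> $\Phi_b$ is a Slater vector for $P_b$, for every $b\in a+\mathfrak h$.

### 4.2. Thoma parameters are fermion positions

The particle–hole operators $c^*(f)=\psi^*(P_+f)+\psi(P_-\bar f)$ also satisfy the CAR. Call a real orthonormal basis *adapted* if each of its elements is supported in one half-line. For a set $\Delta$ bounded away from $0$, put $N_\Delta=\sum c^*(e_k)c(e_k)$, summed over an adapted basis of $L^2(\Delta)$.

Let $C=\{|x|>\varepsilon\}$. The operator $N_C$ has finite expectation in the vectors of Proposition 5. The projection onto $\{N_C<\infty\}$ commutes with all the fields, so it is the identity. Consequently
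$$\mathcal F=\Lambda(L^2(C))\otimes\ker N_C. \tag{8}$$
The first factor is the $L^2$ space of finite configurations in $C$ with Lebesgue measure. These factorizations are compatible as $\varepsilon$ decreases. They define a projection-valued measure $E'$ on configurations in $\mathbb R\setminus\{0\}$.

In the vector $\Phi_b$, the measure $E'$ is determinantal with kernel $\mathcal K_b$ (cf. [AL]). Indeed, take disjoint sets $\Delta_i$, each within a half-line, and adapted bases for them. By Wick's formula the occupation numbers form a discrete determinantal process whose matrix is that of $\mathcal K_b$. Within one half-line, the variance of a partial sum of occupation numbers is at most its mean. So almost sure finiteness of $N_{\Delta_i}$ forces its mean to be finite, which is the required Hilbert–Schmidt condition. The joint factorial moments of the $N_{\Delta_i}$ are then the required polynomials in traces.

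By Proposition 5, $E$ and $E'$ have the same expectations in $e_h$ for all $h$ in a dense complex affine subspace of $\mathfrak h$. (The correlation functions determine the law, since the counts have exponential moments.) For a bounded operator $D$, the function $\langle De_h,e_{h'}\rangle$ is holomorphic in $h$ and antiholomorphic in $h'$, so it is determined by its diagonal. Hence
$$E=E'\quad\text{on }H_0=\mathcal F_0.$$
In particular, $M_b$ has kernel $\mathcal K_b$ for every $b\in a+\mathfrak h$. This proves Theorem 1(2).

### 4.3. Proof of Theorem 1(3)

Fix any $b\in a+\mathfrak h$. In (8), expand $\Phi_b=\sum_i u_i\otimes\phi_i$. Here $(u_i)$ is an orthonormal basis of $\Lambda(L^2(C))$ whose elements have definite charges $q_i$.

Let $V_q$ be the closed span of the vectors obtained by applying bounded functions of the inner part to the $\phi_i$ with $q_i=q$. These vectors have charge $-q$. Put
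$$\mathcal L_\varepsilon=\Lambda(L^2(C))\otimes\bigoplus_qV_q .$$
This is the subspace generated from $\Phi_b$ by $E'$ and by the fields supported in $C$. The spaces $\mathcal L_\varepsilon$ increase as $\varepsilon\downarrow0$, and by irreducibility their union is dense.

The charge-zero part of $\mathcal L_\varepsilon$ is $\bigoplus_q\Lambda_q\otimes V_q$, where $\Lambda_q$ is the $L^2$ space of outer configurations of charge $q$. The spectral type of the inner part on $V_q$ is
$$\sum_{q_i=q}\langle E'(\cdot)\phi_i,\phi_i\rangle=M_b(\text{inner part}\in\cdot\,,\ q_\varepsilon=q).$$
So $E$ has type $M_b^{(\varepsilon)}$ on $\mathcal L_\varepsilon\cap\mathcal F_0$. It follows that
$$E\text{ has spectral type }M_b^\sharp\text{ on }H_0,\quad\text{for every }b\in a+\mathfrak h. \tag{9}$$
Together with §2.4, this proves part 3. ∎

### 4.4. Proof of Theorem 1(4)

Take $b=a$ and disintegrate the second factor of (8) over the inner part $\eta$. Then $\Phi_a=\int^\oplus\Phi_\eta$, with $\Phi_\eta\in\Lambda(L^2(C))\otimes\mathcal G_\eta$. Let $\rho_\eta$ be the normalized reduced state of $\Phi_\eta$ on the first factor.

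**Step 1: $\rho_\eta$ is almost surely quasi-free.** First condition only on the configuration in $D=\{\delta<|x|\le\varepsilon\}$. In the factorization $\mathcal F=\Lambda(L^2(D))\otimes\ker N_D$, the vector $\Phi_a$ is a vector-valued function $\Phi(y_1,\dots,y_n)$. The conditional state is the vector state of $\Phi(y_1,\dots,y_n)$.

The average of this function over a small cube $\Delta_1\times\dots\times\Delta_n$ is a multiple of
$$\Big(\prod_kc(e_k)c^*(e_k)\Big)\,c(1_{\Delta_n})\cdots c(1_{\Delta_1})\,\Phi_a,$$
where $(e_k)$ is an adapted basis of $L^2(D)$. Every factor is a $\psi$ or a $\psi^*$. So this vector is a norm limit of multiples of Slater vectors. By Lebesgue differentiation, the same is true of $\Phi(y_1,\dots,y_n)$ almost everywhere. Its state is therefore quasi-free.

Now let $\delta\downarrow0$. The conditional expectations of each monomial in the fields supported in $C$ form a bounded martingale, which converges to the value of $\rho_\eta$ on that monomial. Using a countable dense set of test functions, we see that Wick's formula passes to the limit.

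**Step 2: rigidity makes $\rho_\eta$ pure.** Let $S$ be the covariance of $\rho_\eta$. Let $\pi_n$ project onto the first $n$ vectors of an adapted basis of $L^2(C)$, and put $S_n=\pi_nS\pi_n$.

The variable $Q_n=\sum_{k\le n}\psi^*(e_k)\psi(e_k)$ has characteristic function $\det(1+(e^{i\theta}-1)S_n)$. After a deterministic shift it converges in probability to $q_\varepsilon$. By rigidity, $q_\varepsilon$ is constant under $\rho_\eta$. Since
$$|\det(1+(e^{i\theta}-1)S_n)|^2\le\exp\big(-2(1-\cos\theta)\,\mathrm{tr}(S_n-S_n^2)\big),$$
we get $\mathrm{tr}(S_n-S_n^2)\to0$. But $S_n-S_n^2\ge\pi_n(S-S^2)\pi_n\ge0$. Hence $S$ is a projection and $\rho_\eta$ is pure.

**Step 3: conclusion.** Purity means that $\Phi_\eta$ is a simple tensor. So in almost every fibre the vectors $\phi_i$ of §4.3 are proportional to one another. Thus $E'$ is multiplicity free on each $\mathcal L_\varepsilon$.

Take two operators commuting with $E'$. Their compressions to $\mathcal L_\varepsilon$ commute with each other. Letting $\varepsilon\to0$ shows that the operators themselves commute. So $E'$ is multiplicity free, and Theorem 1 is proved. ∎

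We will need one more consequence of irreducibility.

**Lemma 6.** *Let $F_n$ be uniformly bounded functions of $\omega\cap[-\varepsilon_n,\varepsilon_n]$, where $\varepsilon_n\to0$. Then $\int F_n\,d\nu-\int F_n\,dM_a\to0$ for every probability measure $\nu\ll M_a^\sharp$.*

*Proof.* Every weak limit point of the operators $\int F_n\,dE'$ commutes with all the fields, so it is a scalar. Both $\nu$ and $M_a$ are spectral measures of unit vectors. ∎

## 5. Proof of Theorem 2(a)–(c)

From now on $a=zx^{-s}$ with $z=e^{i\tau}$. We write $\varphi$, $W$, $P$ for $\varphi_a$, $W_a$, $P_a$. Up to an additive constant, $\varphi(u)=2\,\mathrm{Im}[z\Gamma(-s)(-iu)^s]$. That is,
$$\varphi(u)=\pm\frac{v_\pm}s|u|^s,\qquad\varphi'(u)=v_\pm|u|^{s-1}\qquad(\pm u>0). \tag{10}$$
Let $w=e^{i\varphi}$, and let $j$ be its inverse Fourier transform.

### 5.1. Asymptotics

Take $\chi\in C_c^\infty(\mathbb R\setminus\{0\})$ and write $\chi(y)=\int\check\chi(t)e^{ity}dt$. The Fourier transform of $\chi(y/\varepsilon)j(y)$ is
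$$w_\varepsilon(u)=\int\check\chi(t)\,w(u+t/\varepsilon)\,dt.$$
With $\lambda=\varepsilon^{1-p}$, homogeneity gives
$$|w_\varepsilon(\varepsilon^{-p}u)|=\Big|\int\check\chi(t)\,e^{i\lambda(\varphi(u+t/\lambda)-\varphi(u))}dt\Big|\longrightarrow|\chi(\varphi'(u))|\qquad(\varepsilon\to0).$$
We have $\int\check\chi=0$, and $|\varphi(u+h)-\varphi(u)|\le C|h||u|^{s-1}$ for all $h$. So the left side is at most $C\min(1,|u|^{s-1})$, which lies in $L^2$. Thus $j$ is locally square integrable away from $0$, and
$$\varepsilon^p\int|\chi(y/\varepsilon)|^2|j(y)|^2dy\longrightarrow\frac1{2\pi}\int|\chi(\varphi'(u))|^2du. \tag{11}$$

Let $N(\varepsilon)=\#\{i:\alpha_i>\varepsilon\}$. Its mean under $M_a$ is
$$\|1_{x>\varepsilon}WP_-\|_{HS}^2=\int_\varepsilon^\infty(y-\varepsilon)|j(y)|^2dy,$$
and this is finite by §4.2. By (11), $\int_y^{2y}|j|^2=O(y^{-p})$ for small $y$. Since $p>1$, a dyadic sum bounds the contribution of $y>R\varepsilon$ by $O((R\varepsilon)^{1-p})+O(1)$. So (11) yields
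$$\varepsilon^{p-1}\,\mathbb EN(\varepsilon)\longrightarrow\frac1{2\pi}\int\max(\varphi'(u)-1,0)\,du=c_\alpha .$$

Also $\mathrm{Var}\,N(\varepsilon)\le\mathbb EN(\varepsilon)$. Apply Chebyshev's inequality and the Borel–Cantelli lemma along the sequence $\varepsilon^{p-1}=n^{-2}$, and then use monotonicity. This gives $\varepsilon^{p-1}N(\varepsilon)\to c_\alpha$ almost surely for $M_a$.

Finite modifications do not affect this limit, so it holds for $M_a^\sharp$ too. The same argument applies to $\beta$. Since $p-1=s/(1-s)$, part (a) follows.

### 5.2. The range $\tau<\pi s/2$

Put
$$\xi_k=e^{-i\tau/s}\big(\Gamma(1+s)(k-\tfrac12)\big)^{1/s},\qquad b(x)=\sum_{k\ge1}e^{-\xi_kx}.$$
The condition on $\tau$ gives $\mathrm{Re}\,\xi_k>0$.

Apply the midpoint rule with step $\Gamma(1+s)x^s$ to the function $r\mapsto\exp(-e^{-i\tau/s}r^{1/s})$, whose second derivative is integrable. This gives $b(x)=zx^{-s}+O(x^s)$ as $x\to0$. At infinity, $b$ decays exponentially. Hence $b-a\in\mathfrak h$, and by (9) the spectral type is $M_b^\sharp$.

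The multiplier associated with $e^{-\xi x}$ is a constant times the Blaschke factor $(\bar\xi+iu)/(\xi-iu)$. So for the $n$-th partial sum of $b$, the projection is $P_-$ plus the projection onto the span of $e^{-\xi_1x},\dots,e^{-\xi_nx}$ in $L^2(\mathbb R_+)$. The multipliers converge pointwise, by dominated convergence. Therefore

> $\mathcal K_b$ is the projection onto the closed span of the $e^{-\xi_kx}$ in $L^2(\mathbb R_+)$.

Thus $M_b$ has no negative points. So $M_b^\sharp$ has finitely many, and each finite number occurs with positive probability.

Now let $\tau=0$, and let $Y$ have variances $1/(\xi_i+\xi_j)$. This differs from the matrix in (c) only by a scale factor. Let $Y_n$ be its $n\times n$ corner. By [BP, Proposition 1], the eigenvalues of $Y_nY_n^*$ have density proportional to $\det[e^{-\xi_kx_i}]^2$. They therefore form the determinantal process of the $n$-th projection above.

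We have $\mathbb E\|Y\|_{HS}^2=\int b^2dx<\infty$. So $Y$ is almost surely Hilbert–Schmidt, and its Gaussian norm has all moments. Letting $n\to\infty$, the eigenvalues converge, and so do their correlation measures. Hence the eigenvalues of $YY^*$ have law $M_b$. This proves (c).

### 5.3. The critical angle

For $\pi s/2<\tau<\pi-\pi s/2$, both $c_\alpha$ and $c_\beta$ are positive. By symmetry, it remains to prove (b) for $\tau=\pi s/2$.

In that case $c_\alpha>0$, and $w(u)=1$ for $u>0$. Take a nonzero $\chi$ supported in $(-2,-1)$. By the Riemann–Lebesgue lemma,
$$w_\varepsilon(u/\varepsilon)\longrightarrow\int_{t>-u}\check\chi(t)\,dt,$$
which is a nonzero function of $u$. Fatou's lemma gives $\int_{-2\varepsilon}^{-\varepsilon}|j|^2\ge c/\varepsilon$ for all small $\varepsilon$.

So the expected number of negative points, $\int_{y<0}|y||j(y)|^2dy$, is infinite. Variances of counts are at most their means, so the number itself is almost surely infinite. This proves (b). ∎

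## 6. Proof of Theorem 2(d), (e)

For a bounded real function $f$ vanishing near $0$, put $\Sigma_f=\sum_{x\in\omega}\mathrm{sgn}(x)f(x)$. Write $D=P-P_-$. The first two correlation functions of $M_a$ give
$$\mathrm{Var}\,\Sigma_f=\|fD\|_{HS}^2-\mathrm{tr}(fDfD)=\tfrac12\|[f,P]\|_{HS}^2. \tag{12}$$
In §§6.1 and 6.2 we assume that $\tau$ is not critical, that is, $v_+v_-\ne0$.

### 6.1. The commutator kernel is bounded

Let $\mathcal E=L^2((0,\infty),\,r^{s-1}dr/\Gamma(s))$. For $u\ne0$, let $e^\pm(u)\in\mathcal E$ be the function $r\mapsto(r\mp iu)^{-1}$. Its norm is a constant times $|u|^{s/2-1}$. The norm of its $u$-derivative is a constant times $|u|^{s/2-2}$. Define the improper integrals
$$G^\pm(x)=\frac1{2\pi}\int e^{i(\varphi(u)-xu)}\,e^\pm(u)\,du\in\mathcal E .$$

**Lemma 7.** *The functions $G^\pm$ are bounded on $\mathbb R$ and continuous away from $0$. Suppose in addition that $v_+,v_->0$. Then $G^\pm(x)\to G^\pm(0)$ as $x\uparrow0$. As $x\downarrow0$,*
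$$G^\pm(x)=G^\pm(0)+\sum_{k\in\{+,-\}}\Big(\frac{|u_k'(x)|}{2\pi}\Big)^{1/2}e^{i\vartheta_k(x)}\,e^\pm(u_k(x))+o(1), \tag{13}$$
*where*
$$u_\pm(x)=\pm(v_\pm/x)^p,\qquad\vartheta_\pm(x)=\pm\Big(\frac{1-s}s\,v_\pm^p\,x^{1-p}-\frac\pi4\Big).$$

*Proof.* We treat the half-line $u>0$ and write $v=v_+$; the other half-line is analogous. For $x\ne0$ put $u_0=|v/x|^p$. Choose $\chi\in C_c^\infty(0,\infty)$ equal to $1$ near $1$, and split the integral using $\chi(u/u_0)$.

On the support of $1-\chi(u/u_0)$ we have $|\varphi'(u)-x|\ge cu^{s-1}$. One integration by parts bounds the contribution of $u>U$ by $CU^{-s/2}$, uniformly in $x$. The same bound holds for $x=0$ without the cutoff. Near $u=0$ the integral converges absolutely. So this part is bounded and continuous, and as $x\to0$ it tends to the whole integral at $x=0$.

Put $\lambda=u_0^s$. Let $\mathcal D_\Lambda f(r)=\Lambda^{-s/2}f(r/\Lambda)$, which is a unitary operator on $\mathcal E$. The other part equals
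$$\frac1{2\pi}\,\mathcal D_{u_0}\;\lambda^{1/2}\int e^{i\lambda(vu^s/s-\mathrm{sgn}(x)|v|u)}\,\chi(u)\,e^\pm(u)\,du .$$
The amplitude is fixed, smooth and compactly supported. The phase has a single nondegenerate critical point, $u=1$, if $xv>0$, and none otherwise. The method of stationary phase gives a bound uniform in $\lambda>0$, and gives the stated asymptotics as $\lambda\to\infty$. ∎

**Lemma 8.** *On $(\mathbb R\setminus\{0\})^2$, the distribution $(x-y)P(x,y)$ is the bounded continuous function*
$$C(x,y)=z\,\langle G^+(x),G^-(y)\rangle-\bar z\,\langle G^-(x),G^+(y)\rangle .$$

*Proof.* First replace $a$ by $a_\delta=ae^{-\delta x}$, so that $\varphi'$ is bounded. Then $[X,W]=\varphi'W$, and hence $[X,P]=W[\varphi',P_-]W^*$.

The multiplier $\varphi'$ is convolution with $a_\delta(x)1_{x>0}+\overline{a_\delta(-x)}1_{x<0}$. So $[\varphi',P_-]$ has kernel
$$a_\delta(x-y)1_{x>0>y}-\overline{a_\delta(y-x)}\,1_{y>0>x}.$$
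Substitute $a_\delta(x)=z\int_0^\infty e^{-(r+\delta)x}r^{s-1}dr/\Gamma(s)$. This writes the kernel as an integral of rank-one kernels. They are built from the functions $e^{-(r+\delta)|x|}1_{\pm x>0}$, whose Fourier transforms are $(r+\delta\mp iu)^{-1}$.

Now pair with test functions $f\in C_c^\infty(\mathbb R\setminus\{0\})$ and let $\delta\to0$. Each of the two factors in the $r$-integral is bounded by $\int|\hat f(u)|\,|r+iu|^{-1}du$. This bound is $O(\log(1/r))$ at $0$ and $O(1/r)$ at infinity. So dominated convergence applies and gives the formula. ∎

For real $g\in C_c^\infty(\mathbb R)$, Lemma 8 gives
$$\|[g,P]\|_{HS}^2=\iint\Big(\frac{g(x)-g(y)}{x-y}\Big)^2|C(x,y)|^2\,dx\,dy\le\mathrm{const}\cdot\|g\|_{\dot H^{1/2}}^2 . \tag{14}$$

**Proof of (d).** We use the criterion of [GP]. A point has zero $H^{1/2}$-capacity. So there are functions $g_n\in C_c^\infty(-\varepsilon,\varepsilon)$, equal to $1$ near $0$, with $\|g_n\|_{\dot H^{1/2}}\to0$. By (12) and (14), $\mathrm{Var}\,\Sigma_{1-g_n}\to0$.

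The difference $\Sigma_{1-g_n}-q_\varepsilon$ depends only on the inner part. Hence $M_a$ is rigid, and Theorem 1(4) gives multiplicity one on the cone. By (a), $m$ is almost surely a function of $\omega/m$. So the multiplicity is also one on $\Omega$. ∎

### 6.2. Fluctuations determine the angle

For $\tau<\pi s/2$, part (a) does not determine $\tau$, because a change in $c_\alpha$ can be absorbed into $m$. We use fluctuations instead. The ratio $\rho=(v_+/v_-)^p\in(0,1]$ is strictly decreasing in $\tau$ on this range.

**Lemma 9.** *Let $\tau<\pi s/2$ and let $g\in C_c^\infty(0,\infty)$ be real. Under $M_a$, the fourth central moments of $\Sigma_{g(\cdot/\varepsilon)}$ are bounded, and the variances converge as $\varepsilon\to0$ to a limit $V_\rho(g)$. For fixed $s$, the functional $V_\rho$ determines $\rho$.*

*Proof.* By [So], the fourth cumulant of $\Sigma_f$, for $f=g(\cdot/\varepsilon)$, is a linear combination of the traces $\mathrm{tr}(f^{l_1}P\cdots f^{l_n}P)$ with $\sum l_i=4$. Its coefficients sum to zero. As in [BD], the bound
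$$\|Pf^k(1-P)f^lP\|_1\le\|[f^k,P]\|_{HS}\,\|[f^l,P]\|_{HS}$$
shows that each trace differs from $\mathrm{tr}(Pf^4P)$ by $O(\|f\|_\infty^2\|[f,P]\|_{HS}^2)$. By (14) this is bounded in $\varepsilon$. The first claim follows.

For the variance, insert (13) into Lemma 8. Three kinds of terms appear.

* The terms involving only $G^\pm(0)$ give a constant, which is the limit of $C(x,x)$ as $x\uparrow0$. On the negative half-line, $C(x,y)/(x-y)$ is the locally square integrable kernel of $P-P_-$. Since $C$ is continuous, $C(x,x)=0$ there. So the constant is zero.
* The cross terms tend to zero, because $\mathcal D_\Lambda\to0$ weakly as $\Lambda\to\infty$.
* The remaining terms are computed from the identity
$$z\langle e^+(u),e^-(u')\rangle-\bar z\langle e^-(u),e^+(u')\rangle=-i\,\frac{\varphi'(u)-\varphi'(u')}{u-u'},$$
which follows from $\varphi'(u)=2\,\mathrm{Re}\,z\int(r-iu)^{-1}r^{s-1}dr/\Gamma(s)$.

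Thus $C(\varepsilon x,\varepsilon y)\to0$ if $x<0$ or $y<0$. For $x,y>0$,
$$C(\varepsilon x,\varepsilon y)=\frac{x-y}{2\pi i}\sum_{k,l}e^{i(\vartheta_k(\varepsilon x)-\vartheta_l(\varepsilon y))}\,\frac{|u_k'(x)u_l'(y)|^{1/2}}{u_k(x)-u_l(y)}+o(1).$$
Substitute this into (14). Dominated convergence applies, and the Riemann–Lebesgue lemma removes the products of distinct terms. We obtain
$$V_\rho(g)=\frac1{8\pi^2}\iint_{\mathbb R^2}\Big(\frac{g(\varphi'(u))-g(\varphi'(u'))}{u-u'}\Big)^2du\,du' .$$

Put $u=\pm v_\pm^pe^t$ and $\gamma(t)=g(e^{-(1-s)t})$. Then
$$V_\rho(g)=\kappa(g)-\frac1{8\pi^2}\iint\frac{\gamma(t)\gamma(t')}{\cosh^2\frac12(t-t'+\log\rho)}\,dt\,dt',$$
where $\kappa(g)$ does not depend on $v_\pm$. Let $\gamma$ run through an approximate identity. The double integral tends to $\cosh^{-2}(\frac12\log\rho)$, which determines $\rho\in(0,1]$. ∎

### 6.3. Proof of (e)

Suppose that $T_{s,\tau}$ and $T_{s',\tau'}$ are not disjoint. Then some probability measure $\nu_0$ on $\Omega$ is absolutely continuous with respect to both spectral types.

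By (a), we have $s=s'$, and the ratios $c_\beta:c_\alpha$ agree. On the interval $[\pi s/2,\,\pi-\pi s/2]$, the ratio $c_\beta/c_\alpha=(|v_+|/v_-)^p$ increases strictly from $0$ to $\infty$. Part (b) separates this interval and the two outer intervals from one another. By symmetry, it remains to treat the case $\tau,\tau'<\pi s/2$.

Multiplying $z$ by a positive number only rescales the lengths, so it does not change the representation. It multiplies $v_\pm$ by the same number and leaves $\rho$ unchanged. All the computations above remain valid. We may therefore normalize the second weight $a'$ so that the two constants $c_\alpha$ agree.

By (a), $m$ is then the same function of $\omega/m$ for both representations. So $\nu_0$ lifts to a probability measure $\nu$ on the cone with $\nu\ll M_a^\sharp$ and $\nu\ll M_{a'}^\sharp$.

Fix $g$ as in Lemma 9. Let $Y_n$ be $\Sigma_{g(n\,\cdot)}$ minus its $M_a$-mean. Applying Lemma 6 to both weights gives
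$$\int F(Y_n)\,dM_a-\int F(Y_n)\,dM_{a'}\longrightarrow0$$
for every bounded continuous $F$.

In particular, $(Y_n)$ is tight under $M_{a'}$. Its variances under $M_{a'}$ are bounded, so its means are bounded as well. By Lemma 9, the fourth moments of $Y_n$ are then bounded under both laws. Hence the first two moments agree asymptotically, and $V_\rho(g)=V_{\rho'}(g)$.

This holds for every $g$. So $\rho=\rho'$, and therefore $\tau=\tau'$. ∎
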